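\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ba}{\mathbf a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}

\title[Sharp curvature estimates with rough right-hand sides]
{Sharp Interior Curvature Estimates for the Scalar Curvature Equation with Rough Right-Hand Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u$ define a $2$-admissible graph of bounded slope over a ball in $\R^n$, $n\ge2$, with
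\[
\sigma_2(\kappa[u])=f,\qquad 0<\lambda\le f\le\Lambda .
\]
Assuming no convexity of $u$ and no modulus of continuity for $f$, we prove an interior weak $L^{p_*}$ estimate for the curvature, where $p_*=(\sqrt\Lambda+\sqrt\lambda)/(\sqrt\Lambda-\sqrt\lambda)$. The strong $L^{p_*}$ estimate is false. A second estimate controls the curvature by the mean oscillation of $f$. It gives $L^p$ bounds for all finite $p$ when $f\in\mathrm{VMO}$, and a pointwise bound when $f$ has Dini mean oscillation or $Df\in L^{n,1}$. The proof uses a family of obstacle problems for forced translating solitons and a flux inequality at their free boundaries.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kappa[u]=(\kappa_1,\dots,\kappa_n)$ be the principal curvatures of the graph of $u\in C^4(B_{10})$, where $B_{10}\subset\R^n$ and $n\ge2$. We consider the scalar curvature equation
\begin{equation}\label{eq:main}
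\sigma_2(\kappa[u])=f(x),\qquad \kappa[u]\in\Gamma_2=\{\sigma_1>0,\ \sigma_2>0\},
\end{equation}
under the sole assumptions
\begin{equation}\label{eq:hyp}
|Du|\le L,\qquad \lambda\le f\le\Lambda\qquad\text{in }B_{10},
\end{equation}
where $0<\lambda<\Lambda$. Unless we say otherwise, the positive constants $C,c,N$ depend only on $n,L,\lambda,\Lambda$. Our first result is the following.

\begin{theorem}\label{thm:A}
Assume \eqref{eq:main} and \eqref{eq:hyp}, and put
\[
p_*=\frac{\sqrt\Lambda+\sqrt\lambda}{\sqrt\Lambda-\sqrt\lambda},\qquad \alpha=\frac{p_*-1}{p_*-1+14n}.
\]
Then $[Du]_{C^{\alpha}(B_1)}\le C$, and
\begin{equation}\label{eq:weak}
|\{x\in B_1:|\kappa(x)|>M\}|\le CM^{-p_*}\qquad\text{for all }M>0.
\end{equation}
\end{theorem}

Estimate \eqref{eq:weak} is optimal for every $n$ and every ratio $\Lambda/\lambda$: even among convex solutions there is no bound for $\|\kappa\|_{L^{p_*}(B_1)}$ (Proposition~\ref{prop:sharp}). We do not claim that $\alpha$ is optimal.

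The second result measures the gain from small oscillation. Write $f_{\mathcal B}$ for the mean of $f$ over a ball $\mathcal B$, and set
\[
\omega_f(t)=\sup\Big(\frac1t\sum_i\int_{\mathcal B_i}|f-f_{\mathcal B_i}|^2\Big)^{1/2},
\]
where the supremum is over families of disjoint balls in $B_{10}$ with $\sum_i|\mathcal B_i|\le t$. Quantities of this type go back to \cite{JN,GR}.

\begin{theorem}\label{thm:B}
Assume \eqref{eq:main} and \eqref{eq:hyp}. For $0<t\le1$ we have
\[
|\kappa|\le C\exp\Big(C\int_t^1\omega_f(\tau)\frac{d\tau}{\tau}\Big)
\]
on $B_1$, outside a set of measure at most $t$.
\end{theorem}

Let $\eta_f(r)$ be the supremum of $|\mathcal B|^{-1}\int_{\mathcal B}|f-f_{\mathcal B}|$ over balls $\mathcal B\subset B_{10}$ of radius at most $r$.

\begin{corollary}\label{cor}
Assume \eqref{eq:main} and \eqref{eq:hyp}.
\begin{enumerate}
\item[(i)] For each $p<\infty$, the norm $\|\kappa\|_{L^p(B_1)}$ is bounded in terms of $n,L,\lambda,\Lambda,p$ and a majorant of $\eta_f$ tending to zero at the origin.
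\item[(ii)] $\sup_{B_1}|\kappa|\le C\exp\big(C\int_0^1\eta_f(r)\,dr/r\big)$.
\item[(iii)] $\sup_{B_1}|\kappa|\le C\exp\big(C\|Df\|_{L^{n,1}(B_{10})}\big)$.
\item[(iv)] $\sup_{B_1}|\kappa|\le C(1+\|Df\|_{L^\infty(B_{10})})^{C}$.
\end{enumerate}
\end{corollary}

The integral in (ii) is finite for Dini continuous $f$, and also for functions such as $1+1/\log(20/|x|)$, which are not Dini continuous. By scaling and covering, all the statements hold for any two concentric balls. Since Theorem~\ref{thm:A} controls a H\"older norm of the normal $\nu$, part (ii) also applies to Dini continuous right-hand sides $f(X,\nu)$.

Interior estimates for \eqref{eq:main} began with Heinz \cite{Heinz} in dimension two. They fail for $\sigma_k$ when $k\ge3$ \cite{Urbas}. For $C^2$ data, Guan--Qiu \cite{GQ} treated solutions with $\sigma_3$ bounded below, and Qiu \cite{Qiu} settled dimension three. For constant $f$, Fan--Shankar \cite{FS} studied dimension four, and Qiu--Yan \cite{QY} proved the estimate in all dimensions. They indicate an extension to smooth $f(X,\nu)$ and leave H\"older data open. Lipschitz data were reached by Chen--Jian--Zhou \cite{CJZ} for convex solutions and by Liang \cite{Liang} for semi-convex solutions. Liang also asked how little regularity of $f$ suffices. Corollary~\ref{cor}(iv) is the main theorem of \cite{Liang} with the semi-convexity removed. The other statements above address the question.

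More is known for the Hessian equation $\sigma_2(D^2u)=f$. Li--Wu \cite{LW} proved the interior estimate in all dimensions. It was extended to H\"older data by Chen--Zhou--Zhu \cite{CZZ} and to Dini data by Hung--Liu--Trudinger \cite{HLT}. Lyu \cite{Lyu1} obtained $W^{2,p}$ estimates for continuous $f$. For bounded $f$, estimates in $C^{1,\alpha}$ and $W^{2,1+\varepsilon}$ with some $\varepsilon>0$ are in \cite{Lyu2}; see also He \cite{He}. These results follow the Monge--Amp\`ere theory of \cite{C90,DF,DFS}, in which continuity of $f$ does not give a Hessian bound \cite{Wang}. The exponent $p_*$ was found for the planar Monge--Amp\`ere equation by Lu--Yan--Yu--Zhou \cite{LYYZ}. The higher-dimensional Monge--Amp\`ere case is in \cite{MA}, where an obstacle problem also appears. These results do not transfer to \eqref{eq:main} by perturbation. Freezing the gradient produces an error quadratic in the curvature, while $f$ has size one.

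We now outline the proof. For each large $s$, let $v_s$ be the least function above $u$ that satisfies $H\le s(W^{-1}-c_0)$. Here $H$ is the mean curvature, $W=\sqrt{1+|Dv_s|^2}$, and $c_0>0$ is small. The set $E_s=\{v_s>u\}$ essentially contains $\{|\kappa|>s\}$. Obstacle problems were used in a similar way, in place of the Calder\'on--Zygmund decomposition, in \cite{OSS,DKM}.

There are three ingredients. First, over $E_s$ the graph of $v_s$ is a forced translating soliton. The commutator term in Simons' identity, which \cite{Liang} bounds by semi-convexity, then cancels, and $\sigma_2/\sigma_1$ is a supersolution. The use of this quotient comes from mean curvature flow \cite{HS}. Second, we test this inequality against $-\partial_sv_s$ and use the divergence structure of $\sigma_2$. This bounds from below the rate at which $E_s$ shrinks. The exponent $p_*$ arises from the inequality
\begin{equation}\label{eq:elem}
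(1-\xi)(\Lambda'-f/\xi)\le(\sqrt{\Lambda'}-\sqrt f)^2\qquad(\xi>0).
\end{equation}
Third, a contact set argument shows that the errors made in localizing are summable over dyadic values of $s$.

Section~\ref{sec:alg} contains the algebra, and Section~\ref{sec:env} constructs $v_s$. The flux inequality is proved in Section~\ref{sec:flux}, and the localization errors are estimated in Section~\ref{sec:local}. Sections~\ref{sec:A} and~\ref{sec:B} prove the two theorems. Section~\ref{sec:sharp} gives the examples.

\section{Spectral structure of the admissible cone}\label{sec:alg}

For $p\in\R^n$ put $W=\sqrt{1+|p|^2}$ and $\ba(p)=W^{-1}(I-W^{-2}p\otimes p)$. A graph with gradient $p$ and Hessian $X$ has shape operator $A=\ba(p)X$. We write $H(p,X)$ and $\sigma_2(p,X)$ for its first two curvature functions, and call $(p,X)$ admissible if $\kappa\in\Gamma_2$. Set
\[
F=HI-A,\qquad R=|FA|,\qquad Q=\sigma_2/H .
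\]

\begin{lemma}\label{lem:alg}
If $\kappa\in\Gamma_2$, then $|\kappa|<H$ and $0<F<2H$, and at most one eigenvalue of $F$ is less than $H/4$. On symmetric matrices with positive trace, $Q$ is concave, nondecreasing and homogeneous of degree one, and $Q^{ij}(A^2)_{ij}\ge R^2/(2H^2)$.
\end{lemma}

\begin{proof}
The first statements follow from $|\kappa|^2=H^2-2\sigma_2$. The function $Q=\frac12(H-|A|^2/H)$ is concave. At a diagonal matrix, as in \cite[Lemma 2.1]{Liang}, $(Q^{ij})$ is diagonal with
\[
2H^2Q^{ii}=(H-\kappa_i)^2+\sum_{j\ne i}\kappa_j^2 .\qedhere
\]
\end{proof}

In particular, adding a nonnegative matrix to $X$ preserves admissibility and does not decrease $\sigma_2$. In the next lemma, the term $X^2$ absorbs a change of gradient. Parallel hypersurfaces serve a similar purpose in \cite{QY}.

\begin{lemma}\label{lem:rank}
Let $|p|,|p'|\le L$, and let $(p,X)$ be admissible with $c_0s\le H(p,X)\le s$, where $c_0=c_0(L)>0$. Let $\Pi$ be an orthogonal projection of rank two. Suppose that $k\ge C$, $s\ge k^6$, $|p'-p|\le2k^2/s$, and
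\[
X'\ge X+\frac{X^2}{2ks}+\frac{k^6\Pi-2k^2I}{s}.
\]
Then $\sigma_2(p',X')>\Lambda$.
\end{lemma}

\begin{proof}
Let $X_1=X+X^2/(2ks)+k^6\Pi/s$, and use the index $1$ for quantities at $(p,X_1)$. We have $|X_1|\le Cs$ and $X_1^2\le CX^2+3k^{12}s^{-2}\Pi$. Hence
\[
X_1-X\ge c\Big(\frac{X_1^2}{ks}+\frac{k^6}{s}\Pi\Big).
\]
Since $\sigma_2$ is quadratic and $F>0$, Lemma~\ref{lem:alg} gives
\[
\sigma_2(p,X_1)\ge\tfrac12\tr\big(F_1(A_1-A)\big)\ge c\Big(\frac{R_1^2}{ks^2}+k^6\Big).
\]
Next, $\partial_p\sigma_2(p,X_1)=\tr(A_1F_1(\partial_p\ba)\ba^{-1})$ is bounded by $CR_1$, and $|\partial_p^2\sigma_2(\cdot,X_1)|\le Cs^2$. Therefore
\[
\sigma_2(p',X_1-2k^2s^{-1}I)\ge\sigma_2(p,X_1)-Ck^2R_1/s-Ck^4\ge ck^6-Ck^5>\Lambda .
\]
The mean curvature of this pair is at least $c_0s-Ck^2>0$. So the pair is admissible, and monotonicity finishes the proof.
\end{proof}

\section{The translating envelopes}\label{sec:env}

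\begin{lemma}[Extension]\label{lem:ext}
There is an admissible $\tilde u\in C^4(\R^n)$ with $|D\tilde u|\le C$, such that $\tilde u=u$ in $B_8$ and $|D^2\tilde u|\le C$ outside $B_9$.
\end{lemma}

\begin{proof}
Assume $u(0)=0$, and let $u_0=K(\sqrt{1+|x|^2}-8.6)$. For large $K=K(L)$ we have $u_0<u-1$ in $B_8$, $u_0>u+1$ in $B_{10}\setminus B_9$, and $\zeta:=Du-Du_0\ne0$ in $B_{10}\setminus B_8$. Take a smooth even $\varrho$ with $\varrho(y)=|y|$ for $|y|\ge1$ and $\varrho''>0$ on $(-1,1)$. Put
\[
\tilde u=\tfrac12(u+u_0)+\epsilon\varrho(y),\qquad y=(u-u_0)/(2\epsilon),
\]
and extend $\tilde u$ by $u_0$. With $\vartheta=(1+\varrho'(y))/2$,
\[
D\tilde u=\vartheta Du+(1-\vartheta)Du_0,\qquad
D^2\tilde u=\vartheta D^2u+(1-\vartheta)D^2u_0+\frac{\varrho''(y)}{4\epsilon}\zeta\otimes\zeta .
\]
Suppose admissibility fails at points $x_j$ for a sequence $\epsilon_j\to0$. We may assume that $x_j$ converges and that $y_j\to y\in[-1,1]$. If $|y|=1$, the pair obtained by dropping the last term converges to an admissible pair, a contradiction.

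If $|y|<1$, the coefficient of $\zeta\otimes\zeta$ tends to infinity. The metrics $I+p\otimes p$, for $p$ between $Du$ and $Du_0$, agree on $\zeta^\perp$. Both $D^2u$ and $D^2u_0$ have positive trace on $\zeta^\perp$ in this metric, because $F>0$. Now $\sigma_2(p,X+t\zeta\otimes\zeta)$ is affine in $t$, and its slope is a positive multiple of the trace of $X$ on $\zeta^\perp$. Thus $H$ and $\sigma_2$ tend to $+\infty$, again a contradiction.
\end{proof}

From now on we write $u$ for $\tilde u$, enlarge $L$ accordingly, and put $f=\sigma_2[u]$ on $\R^n$. The bounds $\lambda\le f\le\Lambda$ will be used only in $B_8$. Set
\[
c_0=\tfrac12(1+L^2)^{-1/2},\qquad\varphi(p)=W^{-1}-c_0 .
\]
Then $c_0\le\varphi\le1$ for $|p|\le L$. Put $(a^{ij})=\ba/\varphi$ for $|p|\le L$. Extend it to a smooth positive matrix that equals $I$ for large $|p|$, and define
\[
\cH[v]=a^{ij}(Dv)v_{ij},\qquad h=\cH[u].
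\]
Thus $\cH[v]=H[v]/\varphi(Dv)$ when $|Dv|\le L$, and $|\kappa[u]|\le H[u]\le h\le CH[u]$. Constants denoted by $C_u$ may depend on $u$ and on all other fixed objects, including a compact range for $s$. They do not enter the final estimates.

\begin{lemma}\label{lem:exist}
There is $2\le s_0\le C$ such that, for $s\ge s_0$, there exists $v_s\in C^{1,1}(\R^n)$ with
\[
w_s:=v_s-u\ge0,\qquad\cH[v_s]\le s\ \text{ a.e.},\qquad\cH[v_s]=s\ \text{ in }E_s:=\{w_s>0\}.
\]
Moreover $E_s\Subset B_{10}$, $|D^2v_s|\le C_u$, $|Dv_s|\le L$ and $w_s\le C/s$, and $v_s$ is nonincreasing in $s$.
\end{lemma}

\begin{proof}
We use the standard penalization; see \cite[Chapter 1]{Fr}. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Solve the uniformly elliptic problem
\[
\cH[v]=s\chi((v-u)/\epsilon)\ \text{ in }B_{10},\qquad v=u\ \text{ on }\partial B_{10}
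\]
by \cite[Chapters 13--15]{GT}. Since $h>0$, we have $v\ge u$. Boundary barriers and the maximum principle for the derivatives $v_e$ bound $Dv$ independently of $\epsilon$. The H\"older gradient estimate and the Calder\'on--Zygmund estimate then give uniform $W^{2,p}$ bounds for all $p<\infty$. A limit $v_s$ has the three displayed properties in $B_{10}$, and
\begin{equation}\label{eq:lin}
a^{ij}(Dv_s)(w_s)_{ij}=\big(s-a^{ij}(Dv_s)u_{ij}\big)\one_{E_s}.
\end{equation}
Harnack's inequality shows that $w_s$ grows at most quadratically away from its zero set. Schauder's estimate then gives interior $C^{1,1}$ bounds.

Suppose $\bar v\ge u$ is $C^{1,1}$ and $\cH[\bar v]\le s$. The maximum principle on $\{v_s>\bar v\}\subset E_s$ gives $v_s\le\bar v$. Taking $\bar v=u(x_0)+L^2/(2cs)+cs|x-x_0|^2/2$ with small $c$ gives $w_s(x_0)\le C/s$. If $|x_0|\ge9.5$ and $s\ge s_0$, the tangent paraboloid of opening $cs$ at $x_0$ lies above $u$, so $w_s(x_0)=0$. We extend $v_s$ by $u$. The choices $\bar v=v_s(\cdot+z)+L|z|$ and $\bar v=v_{s'}$ with $s'<s$ give the gradient bound and the monotonicity.
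\end{proof}

The function $v_s$ is smooth in $E_s$. Almost everywhere outside $E_s$ we have $D^2v_s=D^2u$, and so $h\le s$. For $s\ge\sup h$ we have $v_s=u$. The following is Caffarelli's convexity argument at a free boundary \cite{C98}.

\begin{lemma}\label{lem:bdry}
Let $s_j$ be bounded, $x_j\in E_{s_j}$ and $w_{s_j}(x_j)\to0$. Then $\liminf\partial_{ee}w_{s_j}(x_j)\ge0$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Fix $e$ and a bound for $s_j$. Let $-\ell$ be the least limit point of $\partial_{ee}w_{s_j}(x_j)$ over all such sequences, and take a sequence attaining it. Suppose $\ell>0$, and put $d_j=\dist(x_j,\partial E_{s_j})$. If $d_j\not\to0$, a subsequence of $w_{s_j}(x_j+\cdot)$ converges in $C^2$ near $0$. The limit is nonnegative and vanishes at $0$, which contradicts $\ell>0$.

So $d_j\to0$, and a subsequence of $d_j^{-2}w_{s_j}(x_j+d_j\,\cdot)$ converges in $C^1_{\rm loc}$ to some $w\ge0$. By \eqref{eq:lin}, the convergence is $C^2_{\rm loc}$ in $U=B_1\cup\{w>0\}$. In $U$, the function $w$ solves an elliptic equation with constant coefficients and constant right-hand side. Also $w_{ee}\ge-\ell$ in $U$, with equality at $0$. By the strong maximum principle, $w_{ee}=-\ell$ on the maximal interval of $U\cap\R e$ containing $0$. This interval is bounded because $w\ge0$. At both endpoints $w=0$, and hence $w_e=0$. This is impossible.
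\end{proof}

In $E_s$, let $q=q_s$ and $R=R_s$ be the values of $\sigma_2$ and $|FA|$ on the graph of $v_s$. Put $\nu_0=1/W$. The linearized mean curvature operator is
\[
\mathcal L_0=\partial_i\big(\ba^{ij}(Dv_s)\partial_j\big)=\nu_0\Delta+2\langle\nabla\nu_0,\nabla\,\cdot\,\rangle,
\]
where $\Delta$ and $\nabla$ refer to the graph.

\begin{proposition}[Jacobi inequality for the envelope]\label{prop:jacobi}
The graph of $v_s$ is admissible over $E_s$, with $q\ge1/C_u$, and $|D^2v_s|\le Cs$ a.e.\ in $\R^n$. In $E_s$,
\begin{equation}\label{eq:jacobi}
\mathcal L_0q\le Cs|Dq|+Cs^2q-cR^2 .
\end{equation}
If $s_j\to s$, $x_j\to x$, $x_j\in E_{s_j}$ and $w_{s_j}(x_j)\to0$, then
\begin{equation}\label{eq:qbdry}
\liminf q_{s_j}(x_j)\ge s\,f(x)/h(x).
\end{equation}
\end{proposition}

\begin{proof}
Let $\tau$ be the tangential part of the upward vertical unit vector. By the Weingarten and Codazzi equations,
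\[
\nabla\nu_0=-A\tau,\qquad\nabla^2\nu_0=-\nabla_\tau A-\nu_0A^2 .
\]
We insert $H=s(\nu_0-c_0)$ into Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$. With $\mathcal J=\Delta+s\nabla_\tau+|A|^2$, this gives
\[
\mathcal JA=-c_0sA^2,\qquad\mathcal J\nu_0=0 .
\]
By Lemma~\ref{lem:alg},
\begin{equation}\label{eq:JQ}
\mathcal JQ\le-c_0sR^2/(2H^2).
\end{equation}
Hence $Q/\nu_0$ obeys the minimum principle in $E_s$.

Along a sequence as in the statement, $Dw_{s_j}(x_j)\to0$. Lemma~\ref{lem:bdry} and the monotonicity of $Q$ give $\liminf Q[v_{s_j}](x_j)\ge f(x)/H[u](x)$. Since $q=s\varphi Q$, this is \eqref{eq:qbdry}. The minimum principle now gives $Q\ge1/C_u$ in $E_s$. So the graph is admissible and $|A|\le H\le s$. Outside $E_s$ we use $h\le s$ to bound the Hessian.

Finally, $|\nabla\nu_0|\le s$ and $|\Delta\nu_0|\le2s^2$. Multiplying \eqref{eq:JQ} by $s\varphi$ and using the product rule gives \eqref{eq:jacobi}.
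\end{proof}

For $0<\delta\le1$, the difference $\psi=v_s-v_{s+\delta}$ satisfies, a.e.\ in $\R^n$,
\begin{equation}\label{eq:psi}
a^{ij}(Dv_s)\psi_{ij}+b\cdot D\psi=\varsigma:=-\delta\one_{E_{s+\delta}}+(s-h)\one_{E_s\setminus E_{s+\delta}},
\end{equation}
with $|b|\le Cs$ and $\varsigma\ge-\delta$.

\begin{lemma}\label{lem:vel}
We have $0\le\psi\le C\delta/s^2$. Thus $\phi=\phi_s:=-\partial_sv_s$ exists a.e., and
\begin{equation}\label{eq:phi}
0\le\phi_s\le Cs^{-2}\one_{E_s},\qquad w_M=\int_M^\infty\phi_s\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate $\cH[v_s]=s$ and use $|D^2v_s|\ge cs$. Then $y=|Dv_s|^2$ satisfies $a^{ij}y_{ij}\ge cs^2-Cs|Dy|$ in $E_s$. For a large constant $K$, it follows that $a^{ij}(e^{Ky})_{ij}+b\cdot De^{Ky}\ge s^2$. Apply the maximum principle to $\psi+\delta s^{-2}e^{Ky}$ in $E_s$.
\end{proof}

Put $m(x)=\min\{s\ge s_0:w_s(x)=0\}$. Then $E_s=\{m>s\}$, and $h\le m$ a.e.

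\section{The flux inequality}\label{sec:flux}

For $0\le\gamma\in C_c^2(B_8)$ put
\[
\gamma^\sharp=s^2\gamma+|D\gamma|^2/\gamma+|D^2\gamma|,
\]
where the quotient is read as $0$ on $\{\gamma=0\}$. This is a bounded function. Let $Z$ be a smooth nonincreasing function on $(0,\infty)$ which is either constant or satisfies $Z''>0$. Put
\[
Z^\sharp(q)=|Z|+q|Z'|+(Z')^2/Z'',
\]
omitting the last term if $Z$ is constant.

\begin{proposition}[Flux inequality]\label{prop:flux}
Let $s_0\le M<M'$, and let $\Theta\ge0$ be continuous on $[M,M']$. Then
\begin{multline}\label{eq:flux}
\int_M^{M'}\Theta(s)\int_{E_s}\Big[\gamma Z(q)+c\,\gamma|Z'(q)|R^2\phi-C\gamma^\sharp Z^\sharp(q)\phi\Big]dx\,ds\\
\le\int_{E_M\setminus E_{M'}}\gamma\,\Theta(m)(m-h)\,Z(fm/h)\,dx .
\end{multline}
Moreover,
\begin{equation}\label{eq:null}
\Big|\int_{E_M}\gamma(q_M-f)\,dx\Big|\le C\int_M^\infty\!\!\int_{E_s}\big(s|D^2\gamma|+R|D\gamma|\big)\phi\,dx\,ds .
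\end{equation}
The constants do not depend on $\gamma$, $Z$ or $\Theta$.
\end{proposition}

\begin{proof}
\textbf{Step 1: quadratic remainders.} Let $\psi=v_s-v_{s+\delta}$ and $\iota=\delta+|E_s\setminus E_{s+\delta}|$. Equation \eqref{eq:psi} has Lipschitz leading coefficients, and $\psi$ has compact support. We have $\|\varsigma\|_{L^1}+\|\varsigma\|_{L^2}^2\le C_u\iota$ and $\psi\le C\delta$. The energy estimate and the $W^{2,2}$ estimate give
\[
\|D\psi\|_{L^2}^2\le C_u\delta\iota,\qquad\|D^2\psi\|_{L^2}^2\le C_u\iota .
\]
Consequently
\begin{equation}\label{eq:rem}
\int|D\psi|\big(|D^2\psi|+|D\psi|\big)\le C_u\delta^{1/2}\iota .
\end{equation}
The numbers $\iota$ have bounded sum over a partition of mesh $\delta$ of a fixed interval. So errors of size \eqref{eq:rem} disappear as $\delta\to0$.

\medskip\noindent
\textbf{Step 2: the adjoint inequality.} Write $\varphi=\varphi(Dv_s)$. Taylor's formula gives
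\[
\varphi\,\varsigma=\mathcal L\psi+O\big(C_u|D\psi|(|D^2\psi|+|D\psi|)\big),\qquad\mathcal L=\mathcal L_0-s\,\varphi_p(Dv_s)\cdot D .
\]
Let $z=\gamma Z(q)/\varphi$ in $E_s$. There we have
\[
|D\varphi^{-1}|+|\Div\varphi_p|\le Cs,\qquad|\mathcal L_0\varphi^{-1}|\le Cs^2,\qquad|\mathcal L_0\gamma|\le C\gamma^\sharp .
\]
By \eqref{eq:jacobi} and Young's inequality, the formal adjoint satisfies
\begin{align*}
\mathcal L^*z&\ge c\gamma\big(Z''|Dq|^2+|Z'|R^2\big)-C(s\gamma+|D\gamma|)|Z'||Dq|-C\gamma^\sharp(|Z|+q|Z'|)\\
&\ge c\gamma|Z'|R^2-C\gamma^\sharp Z^\sharp=:\mathcal G .
\end{align*}
Both $z$ and $\mathcal G$ are bounded in $E_s$.

Let $d$ be the distance to $\partial E_s$. Choose $\chi_\epsilon\in C_c^\infty(E_s;[0,1])$, equal to $1$ where $d\ge\epsilon$, with $|D^k\chi_\epsilon|\le C\epsilon^{-k}$ for $k=1,2$. Then $\int z\,\mathcal L(\chi_\epsilon\psi)\ge\int\chi_\epsilon\psi\,\mathcal G$. Since $\psi\le C_ud^2$ and $|D\psi|\le C_ud$, bounded convergence lets us remove $\chi_\epsilon$. We obtain
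\begin{equation}\label{eq:discrete}
\delta\int_{E_{s+\delta}}\gamma Z(q_s)+\int_{E_s}\psi\,\mathcal G\le\int_{E_s\setminus E_{s+\delta}}\gamma(s-h)Z(q_s)+C_u\delta^{1/2}\iota .
\end{equation}

\medskip\noindent
\textbf{Step 3: summation.} Multiply \eqref{eq:discrete} by $\Theta(s)$ and sum over a uniform partition $\{s_j\}$ of $[M,M']$. By interior estimates, $q$ and $R$ are continuous on $\{(s,x):m(x)>s\}$. The quotients $\psi/\delta$ converge to $\phi$ boundedly and almost everywhere. So the left side tends to the left side of \eqref{eq:flux}.

A point $x\in E_M\setminus E_{M'}$ contributes to the right side only for the index $j$ with $s_j<m(x)\le s_j+\delta$. For this index $w_{s_j}(x)\le C\delta$. By \eqref{eq:qbdry}, $\limsup Z(q_{s_j}(x))\le Z(fm/h)$. Since $m\ge h$ a.e., Fatou's lemma proves \eqref{eq:flux}.

\medskip\noindent
\textbf{Step 4: the divergence structure.} Put $U_s=Dv_s/W$. The shape operator of $v_s$ is $DU_s$, and its Newton tensor is divergence free. Hence
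\[
\sigma_2[v_s]-\sigma_2[v_{s+\delta}]=\Div\big(\bar F(U_s-U_{s+\delta})\big)
\]
in distributions, where $\bar F$ is the mean of the two Newton tensors. Up to an error of size \eqref{eq:rem}, the integral of this function against $\gamma$ equals
\[
-\int\nu_0^2\langle F\nabla\gamma,\nabla\psi\rangle\,d\mu=\int\psi\big(\nu_0^2F^{ij}\nabla_{ij}\gamma-2\nu_0\langle FA\tau,\nabla\gamma\rangle\big)\,d\mu .
\]
Here the integrals are over the graph of $v_s$ above $E_s$. We have $|F^{ij}\nabla_{ij}\gamma|\le C(s|D^2\gamma|+R|D\gamma|)$. Sum over a partition of $[M,M+\sup h]$ and let $\delta\to0$. This proves \eqref{eq:null}.
\end{proof}

\section{Local energy and gap estimates}\label{sec:local}

Put $V(s,r)=|E_s\cap B_r|$. In this section $M\ge s_0$, $2\le r\le8$, $0<\rho\le1$ and $V=V(M,r)$. We write $C_\rho$ for a constant of the form $C\rho^{-N}$. All cutoffs are fourth powers of standard ones. Thus $|D\gamma|\le C_\rho\gamma^{3/4}$ and $\gamma^\sharp\le C_\rho s^2\gamma^{1/2}$.

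\begin{lemma}\label{lem:mass}
For $s\ge M$ we have $sV(s,r-\rho)+\int_{E_M\cap B_{r-\rho}}h\le C_\rho MV$.
\end{lemma}

\begin{proof}
Take a cutoff $\gamma$ supported in $B_r$ and equal to $1$ on $B_{r-\rho}$. The mean curvature is the divergence of a field of length less than one, and $Dv_s=Du$ outside $E_s$. Hence
\[
\Big|\int_{E_s}\gamma\,(s\varphi(Dv_s)-H[u])\Big|\le C_\rho V\qquad(s\ge M).
\]
Apply this at the levels $s$ and $M$, and use $E_s\subset E_M$ and $H[u]>0$.
\end{proof}

\begin{lemma}[Local energy]\label{lem:energy}
We have
\begin{gather}
\int_M^\infty\!\!\int_{E_s\cap B_{r-\rho}}s^{-1/2}\big(1+q+\phi R^2q^{-1/2}\big)\,dx\,ds\le C_\rho M^{1/2}V,\label{eq:energy}\\
\int_{E_M\cap B_{r-\rho}}(M/h)^{1/2}\le C_\rho V.\label{eq:reverse}
\end{gather}
\end{lemma}

\begin{proof}
Let $\gamma$ be supported in $B_{r-\rho/2}$ and equal to $1$ on $B_{r-\rho}$. Let $\mathcal V$, $\mathcal Q$, $\mathcal D$ be the integrals of $1$, $\gamma q$, $\gamma\phi R^2q^{-1/2}$, respectively, against $s^{-1/2}dx\,ds$ over the set $\{s>M,\ x\in E_s\cap B_{r-\rho/2}\}$. They are finite. By Lemma~\ref{lem:mass}, $\mathcal V\le C_\rho M^{1/2}V$.

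Use \eqref{eq:flux} with $Z=-\sqrt q$, $\Theta=s^{-1/2}$ and $M'>\sup h$. Here $Z^\sharp\le C\sqrt q$, and $\gamma^\sharp\phi\le C_\rho\gamma^{1/2}$ by \eqref{eq:phi}. Thus
\begin{equation}\label{eq:D}
\mathcal D+\int_{E_M}\gamma(m-h)h^{-1/2}\le C_\rho(\mathcal V\mathcal Q)^{1/2}.
\end{equation}
Next, integrate \eqref{eq:null} at level $s$ against $s^{-1/2}ds$. Observe that
\[
s^{1/2}\gamma^{3/4}R\phi=\big(s^{-1/2}\gamma\phi R^2q^{-1/2}\big)^{1/2}\big(s^{-1/2}\gamma q\big)^{1/4}\big(s^{-1/2}s^4\phi^2\big)^{1/4}.
\]
H\"older's inequality and \eqref{eq:D} give
\[
\mathcal Q\le C_\rho\big(\mathcal V+\mathcal D^{1/2}\mathcal Q^{1/4}\mathcal V^{1/4}\big)\le C_\rho\big(\mathcal V+(\mathcal V\mathcal Q)^{1/2}\big).
\]
So $\mathcal Q\le C_\rho\mathcal V$, and \eqref{eq:energy} follows. At each point of $E_M$, either $h\ge M/2$ or $m-h\ge M/2$. Hence \eqref{eq:D} also gives \eqref{eq:reverse}.
\end{proof}

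The first gain over the trivial rate $1/M$ is logarithmic, as in \cite{DF}.

\begin{lemma}\label{lem:log}
For every integer $k\ge1$ we have $MV(M,7)\le C_k(\log M)^{-k}$, where $C_k$ depends also on $k$.
\end{lemma}

\begin{proof}
Let $M'>M$, $\ell=\log(M'/M)$, $r'=r-2\rho/3$ and $K>0$. By \eqref{eq:reverse} at level $s\ge M$ and Lemma~\ref{lem:mass},
\[
|E_s\cap B_{r'}\cap\{Kh<s\}|\le C_\rho K^{-1/2}MV/s .
\]
Integrating in $s$ gives
\[
\int_M^{M'}V(s,r')\,ds\le C_\rho K^{-1/2}\ell\,MV+K\int_{E_M\cap B_{r'}}h\le C_\rho(K^{-1/2}\ell+K)MV .
\]
By Lemma~\ref{lem:mass}, the left side is at least $\ell M'V(M',r-\rho)/C_\rho$. Taking $K=\ell^{2/3}$, we find
\[
M'V(M',r-\rho)\le C_\rho\,\ell^{-1/3}MV(M,r).
\]
Apply this $3k$ times with $\rho=1/(3k)$, starting from radius $8$, along a geometric sequence from $s_0$ to the given level. Levels below $s_0^2$ are trivial.
\end{proof}

The next lemma converts a bound for $|E_s|$ into a bound for the gap $w_s$. Related arguments for the Hessian equation are the contact set estimate of Mooney \cite{Mo} and the passage from $W^{2,1+\varepsilon}$ to $C^{1,\alpha}$ in \cite{Lyu2}.

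\begin{lemma}[Gap estimate]\label{lem:gap}
If $B_\rho(x_0)\subset B_8$, then
\[
\big(\rho\,s\,w_s(x_0)\big)^{7n}\le Cs\,|E_s\cap B_\rho(x_0)| .
\]
\end{lemma}

\begin{proof}
Translate so that $x_0=0$. Let $\theta=sw_s(0)\le C$, which we may assume positive. Put $k=C_1/(\theta\rho)$ and $\ell=1/(ks)$, where $C_1$ is a large constant. Since $w_s$ is $2L$-Lipschitz,
\begin{equation}\label{eq:ball}
x\in\overline B_{\rho/2},\quad sw_s(x)\ge\theta/2\quad\Longrightarrow\quad B_{(1+L)\ell}(x)\subset E_s\cap B_\rho .
\end{equation}
If $s<k^6$, the choice $x=0$ proves the lemma. So assume $s\ge k^6$.

Let $\hat v(x)=\max_y[v_s(y)-|x-y|^2/(2\ell)]$. Since $\ell|D^2v_s|\le1/2$, the maximizer $y$ is unique. We have $|y-x|\le L\ell$ and $0\le\hat v-v_s\le L^2\ell/2$. If $y\in E_s$ and $X=D^2v_s(y)$, then $\hat v$ is smooth near $x$, with
\begin{equation}\label{eq:sup}
D\hat v(x)=Dv_s(y),\qquad D^2\hat v(x)=X(I-\ell X)^{-1}\ge X+\tfrac12\ell X^2 .
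\end{equation}
Put $P=k^2|x|^2-s(\hat v-u)$. Then $P(0)\le-\theta$, and $P\ge0$ on $\partial B_{\rho/2}$. Let $\Gamma$ be the supremum of the affine functions of slope at most $1/k$ that lie below $P$ on $\overline B_{\rho/2}$. Let $\mathcal C=\{\Gamma=P\}\cap\overline B_{\rho/2}$.

At $x\in\mathcal C$ we have $P(x)\le-7\theta/8$. So $x$ is interior and $sw_s(x)\ge\theta/2$. By \eqref{eq:ball}, formula \eqref{eq:sup} applies. Also $|DP(x)|\le1/k$ and $Y:=D^2P(x)\ge0$. Therefore
\[
|Du(x)-Dv_s(y)|\le\frac{2k^2}{s},\qquad D^2u(x)\ge X+\frac{X^2}{2ks}+\frac{Y-2k^2I}{s}.
\]
Since $f(x)\le\Lambda$, Lemma~\ref{lem:rank} shows that at most one eigenvalue of $Y$ exceeds $k^6$.

The set $DP(\mathcal C)$ contains $B_{1/k}$, and $D^2\Gamma=Y$ a.e.\ on $\mathcal C$. By the area formula,
\[
ck^{-n}\le\int_{\mathcal C}\det Y\le k^{6(n-1)}\int_{\mathcal C}\tr Y\le k^{6(n-1)}\Delta\Gamma(\mathcal C),
\]
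where $\Delta\Gamma$ is the Euclidean Laplacian measure of the convex function $\Gamma$. As $|D\Gamma|\le1$, this measure gives mass at most $C\ell^{n-1}$ to each ball of radius $\ell$. A maximal $\ell$-separated subset of $\mathcal C$ therefore has at least $ck^{6-7n}\ell^{1-n}$ points. By \eqref{eq:ball},
\[
|E_s\cap B_\rho|\ge ck^{6-7n}\ell\ge ck^{-7n}/s.\qedhere
\]
\end{proof}

From now on $r\le7$, so that $MV\le C$. We write $\cE$ for any quantity of the form
\begin{equation}\label{eq:E}
\cE=C\rho^{-N}\big(MV(M,r)\big)^{1/N},
\end{equation}
where $C$ and $N$ may increase from line to line.

\begin{lemma}\label{lem:error}
Let $\gamma$ be a cutoff supported in $B_{r-\rho}$ with $\|\gamma\|_{C^2}\le C_\rho$. Then
\[
\int_M^{2M}\!\!\int_{B_{r-\rho}}s^2\phi\le\cE MV,\qquad\Big|\int_{E_s}\gamma(q_s-f)\Big|\le\cE V\quad\text{for all }s\ge M .
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:gap} gives $Mw_M\le\cE$ on $B_{r-\rho}$. Let $\iint$ denote integration over $\{s>M,\ x\in E_s\cap B_{r-\rho}\}$. By \eqref{eq:phi}, $\iint\phi\le\cE V/M$, which proves the first estimate. By \eqref{eq:phi}, \eqref{eq:energy} and H\"older's inequality,
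\begin{gather*}
\iint s\phi\le\Big(\iint\phi\Big)^{1/3}\Big(\iint s^{3/2}\phi\Big)^{2/3}\le\cE V,\\
\iint R\phi\le\Big(\iint\frac{\phi R^2}{s\sqrt q}\Big)^{1/2}\Big(\iint\frac qs\Big)^{1/4}\Big(C\iint s\phi\Big)^{1/4}\le\cE V .
\end{gather*}
The second estimate now follows from \eqref{eq:null}.
\end{proof}

\section{Dyadic decay and proof of Theorem \ref{thm:A}}\label{sec:A}

\begin{proposition}\label{prop:dyadic}
There is a quantity $Y(M,r)$ with $cV(M,r)\le Y(M,r)\le CV(M,r)$ such that
\begin{equation}\label{eq:dyadic}
Y(2M,r-\rho)\le(2^{-p_*}+\cE)\,Y(M,r).
\end{equation}
\end{proposition}

\begin{proof}
Assume $V>0$, and let $\gamma$ be supported in $B_{r-\rho/2}$ and equal to $1$ on $B_{r-\rho}$. Fix constants $\Lambda'\ge\Lambda$ and $P\ge1$. For $0<\epsilon\le C$ put
\[
Z(q)=\tfrac12\Big(\Lambda'-q+\sqrt{(\Lambda'-q)^2+\epsilon^2}\Big).
\]
Then $(\Lambda'-q)_+\le Z\le(\Lambda'-q)_++\epsilon$. If $\Xi$ denotes the square root above, then $Z'=-Z/\Xi$ and $Z''=\epsilon^2/(2\Xi^3)$. For $q\ge\Lambda'$ we have $Z\le\epsilon^2/(2\Xi)$. It follows that $Z^\sharp\le C\epsilon^{-2}$.

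Apply \eqref{eq:flux} on $[M,2M]$ with $\Theta=Ps^{P-1}(2M)^{-P}$. By Lemma~\ref{lem:error}, the left side is at least
\[
\int_{E_M}\gamma(\Lambda'-f)\Big[\Big(\frac{\min\{m,2M\}}{2M}\Big)^P-2^{-P}\Big]-\epsilon^{-2}\cE V .
\]
On the right side, \eqref{eq:elem} with $\xi=h/m$ gives
\[
(m-h)Z(fm/h)\le m\big[(\sqrt{\Lambda'}-\sqrt f)^2+\epsilon\big].
\]
Take $\epsilon=(MV)^{1/(3N)}$, with $N$ the current exponent in \eqref{eq:E}. We obtain
\begin{equation}\label{eq:window}
\int_{E_{2M}}\gamma(\Lambda'-f)\le2^{-P}\int_{E_M}\gamma(\Lambda'-f)+\int_{E_M\setminus E_{2M}}\gamma\Big(\frac m{2M}\Big)^P\Phi(f)+\cE V,
\end{equation}
where
\[
\Phi(f)=(\sqrt{\Lambda'}-\sqrt f)\big[P(\sqrt{\Lambda'}-\sqrt f)-(\sqrt{\Lambda'}+\sqrt f)\big].
\]
We use \eqref{eq:window} twice. For $\Lambda'=\Lambda$ and $P=p_*$, we have $\Phi\le0$ on $[\lambda,\Lambda]$. For $P=p_*+1$, fix $\Lambda'>\Lambda$ so close to $\Lambda$ that $\Phi(\Lambda)\le0$. Then $\Phi(f)\le C_2(\Lambda-f)$ on $[\lambda,\Lambda]$. With this second $\Lambda'$, define
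\[
Y(M,r)=\max\Big\{\int_{E_M\cap B_r}(\Lambda'-f),\ \ 2^{p_*+1}C_2\int_{E_M\cap B_r}(\Lambda-f)\Big\}.
\]
This is comparable to $V(M,r)$, and the two cases of \eqref{eq:window} give \eqref{eq:dyadic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For $j\ge1$ let $M_j=2^js_0$ and $\rho_j=1/(2j^2)$. Put $r_1=7$ and $r_{j+1}=r_j-\rho_j>6$. By Lemma~\ref{lem:log}, the error in \eqref{eq:dyadic} at the $j$th step is at most $Cj^{2N}(C_kj^{-k})^{1/N}$. This is summable when $k$ is large. Iterating \eqref{eq:dyadic} gives
\begin{equation}\label{eq:Vdecay}
V(M,6)\le CM^{-p_*}\qquad(M\ge s_0).
\end{equation}
Since $|\kappa|\le h\le M$ a.e.\ outside $E_M$, this proves \eqref{eq:weak}.

By \eqref{eq:Vdecay} and Lemma~\ref{lem:gap}, $w_M\le CM^{-1-\beta}$ in $B_5$, where $\beta=(p_*-1)/(7n)$. As $|D^2v_M|\le CM$, for $x\in B_2$ and small $z$ we have
\[
|u(x+z)+u(x-z)-2u(x)|\le CM|z|^2+CM^{-1-\beta}.
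\]
The choice $M=|z|^{-2/(2+\beta)}$ bounds this by $C|z|^{1+\alpha}$, since $\alpha=\beta/(2+\beta)$. The characterization of $C^{1,\alpha}$ by second differences completes the proof.
\end{proof}

\section{Mean oscillation and proof of Theorem \ref{thm:B}}\label{sec:B}

\begin{proposition}\label{prop:half}
There are constants $j_0$, $C_3\ge1$ and $c_3>0$ with the following property. Let $j\ge j_0$, $S=2^{-j}$, $\rho=j^{-2}$, $4\le r\le5$ and $M\ge s_0$. Put $\omega=\omega_f(C_3S)+S^{c_3}$. If $V(M,r)\le S$, then
\[
V(e^{C\omega}M,r-\rho)\le S/2 .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:Vdecay}, $MV\le CV^{1-1/p_*}$. For small $c_3$ and large $j_0$, each of the finitely many errors $\cE$ below is therefore at most $S^{2c_3}\le\omega^2$.

Let $K$ be a large constant, to be fixed at the end. If $K^2\omega>1$, it suffices to apply \eqref{eq:dyadic} a bounded number $k$ of times, with $\rho/k$ in place of $\rho$. So assume $K^2\omega\le1$, and put
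\[
\delta=K\omega,\qquad M'=(1+K^2\omega)M,\qquad E=E_M\cap B_r .
\]

\medskip\noindent
\textbf{Step 1: a bound for the velocity.} Let $O$ be the union of all open balls $\mathcal B$ with $|E\cap\mathcal B|>\epsilon_0|\mathcal B|$, where $\epsilon_0$ is a small constant. Then $E\subset O\subset B_6$, and $|O|\le C_3S$ by the maximal inequality. Put $d=\dist(\cdot,\R^n\setminus O)$. For large $j_0$ we have $d\le CS^{1/n}<\rho^2/2$. We claim that
\begin{equation}\label{eq:phid}
\phi_s\le Cd^2\quad\text{in }B_{r-\rho/2},\qquad M\le s\le2M .
\end{equation}
Fix $x\in E\cap B_{r-\rho/2}$. If $d(x)\ge1/M$, the claim follows from \eqref{eq:phi}. Otherwise $d(x)<\ell:=\min\{\rho/2,1/M\}$.

Let $\psi=v_s-v_{s+\epsilon}$ and $d(x)<2t\le\ell$. The ball $B_{2t}(x)$ is not contained in $O$, so $\{\psi>0\}$ fills at most the fraction $\epsilon_0$ of it. In \eqref{eq:psi} we have $t|b|\le C$. The local maximum principle \cite[Theorem 9.20]{GT} gives
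\[
\sup_{B_t(x)}\psi\le C\Big(t^{-n}\int_{B_{2t}(x)}\psi^n\Big)^{1/n}+C\epsilon t^2\le\frac1{16}\sup_{B_{2t}(x)}\psi+C\epsilon t^2,
\]
once $\epsilon_0$ is fixed small. Iterating and using Lemma~\ref{lem:vel}, we get
\[
\psi(x)\le C\epsilon\big(d^2+(d/\ell)^4M^{-2}\big)\le C\epsilon d^2 .
\]
This proves \eqref{eq:phid}.

\medskip\noindent
\textbf{Step 2: smoothing $f$ on $O$.} Take a Whitney cover of $O$ by balls $\mathcal B_i=B_{d(x_i)/100}(x_i)$, with the balls $\frac15\mathcal B_i$ disjoint. Let $\chi_i$ be a corresponding partition of unity, supported in $2\mathcal B_i$. Put $\bar f=\sum\chi_if_{\mathcal B_i}$, so that $\lambda\le\bar f\le\Lambda$ on $O$. Let $o_i^2$ be the mean of $|f-f_{10\mathcal B_i}|^2$ over $10\mathcal B_i$, and let $o=\sum o_i\one_{\mathcal B_i}$. On $\mathcal B_i$,
\[
|\bar f-f_{10\mathcal B_i}|+d|D\bar f|+d^2|D^2\bar f|\le Co_i\le C .
\]
The balls $10\mathcal B_i\subset O$ split into a bounded number of disjoint families. Together with \eqref{eq:phid}, this gives
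\begin{equation}\label{eq:fbar}
\int_O\big(|f-\bar f|^2+o^2\big)\le C\omega^2S,\qquad\phi\big(|D\bar f|^2+|D^2\bar f|\big)\le Co\ \text{ in }E\cap B_{r-\rho/2}.
\end{equation}

\medskip\noindent
\textbf{Step 3: the flux inequality.} Let $\gamma$ be supported in $B_{r-\rho/2}$ and equal to $1$ on $B_{r-\rho}$. Apply \eqref{eq:flux} on $[M,M']$ with $\Theta=1$ twice. First take $Z=1+\delta$ with weight $\gamma\bar f$. Then take $Z=-\sqrt q$ with weight $\gamma\sqrt{\bar f}$.

To justify these weights, replace $\bar f$ by the $C^2$ function $f+\sum_{i\le J}\chi_i(f_{\mathcal B_i}-f)$. On $O$, its gradient is bounded by $C_u$ and its Hessian by $C_u/d$. By \eqref{eq:phid} and dominated convergence, we may let $J\to\infty$.

Adding the two inequalities, with $\xi=h/m$, gives
\begin{multline}\label{eq:osc}
\int_M^{M'}\!\!\int_{E_s}\gamma\Big[(1+\delta)\bar f-\sqrt{\bar fq}\Big]\le\int_{E_M\setminus E_{M'}}\gamma\,m(1-\xi)\Big[(1+\delta)\bar f-\sqrt{\bar ff/\xi}\Big]\\
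+C\int_M^{M'}\!\!\int_{E_s\cap B_{r-\rho/2}}(1+\sqrt q)\big(o+C_\rho s^2\phi\big).
\end{multline}
We estimate the three terms in turn. The integrand on the left is at least $\gamma[\lambda\delta+\frac12(\bar f-q)]$. By Lemma~\ref{lem:error} and \eqref{eq:fbar}, the left side is at least
\[
K^2\omega M\big(\lambda\delta\,V(M',r-\rho)-C\omega S\big).
\]
Since $\xi^{-1/2}\ge1+\frac12(1-\xi)$, the first integrand on the right is at most
\[
m(1-\xi)\Big[\Lambda\delta+|f-\bar f|-\frac\lambda2(1-\xi)\Big]_+\le CM\big(\delta^2+|f-\bar f|^2\big).
\]
Its integral is at most $CK^2\omega^2MS$. Finally, Lemma~\ref{lem:error} with a larger cutoff gives $\int_{E_s\cap B_{r-\rho/2}}q\le CS$. By Cauchy--Schwarz, \eqref{eq:phi}, \eqref{eq:fbar} and Lemma~\ref{lem:error}, the last term of \eqref{eq:osc} is at most $CK^2\omega^2MS+\cE MS$.

Altogether $K^3\omega^2V(M',r-\rho)\le CK^2\omega^2S$, with $C$ independent of $K$. We now fix $K\ge2C$.
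\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Enlarge $j_0$ so that $2C_32^{-j_0}\le1$ and $\sum_{j\ge j_0}j^{-2}\le1$. By \eqref{eq:Vdecay}, there is $M_{j_0}\le C$ with $V(M_{j_0},5)\le2^{-j_0}$. Iterating Proposition~\ref{prop:half} gives levels $M_j$ with $V(M_j,4)\le2^{-j}$ and
\[
\log M_j\le C+C\sum_{i=j_0}^{j-1}\omega_f(C_32^{-i}).
\]
Let $j\ge j_0$ be minimal with $2^{-j}\le t$. Since $\tau^{1/2}\omega_f(\tau)$ is nondecreasing, the sum is at most $C\int_t^1\omega_f(\tau)\,d\tau/\tau$. As $|\kappa|\le M_j$ a.e.\ outside $E_{M_j}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The John--Nirenberg inequality gives $\omega_f(t)\le C\eta_f(Ct^{1/n})$. If $\eta_f(r)\to0$, the bound in Theorem~\ref{thm:B} is $O(t^{-\epsilon})$ for every $\epsilon>0$, which proves (i). Letting $t\to0$ proves (ii). Part (iv) follows from (ii) and $\eta_f(r)\le\min\{\Lambda,2r\|Df\|_{L^\infty}\}$.

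For (iii), let $g$ be the decreasing rearrangement of $|Df|$, and let $a=2n/(n+2)$. The Sobolev--Poincar\'e inequality on each ball gives
\[
\omega_f(t)\le Ct^{-1/2}\Big(\int_0^tg^a\Big)^{1/a}\le Ct^{-1/2}\int_0^t\tau^{1/a}g(\tau)\frac{d\tau}\tau .
\]
By Fubini's theorem, $\int_0^1\omega_f\,dt/t\le C\int_0^1\tau^{1/n}g\,d\tau/\tau\le C\|Df\|_{L^{n,1}}$.
\end{proof}

\section{Optimality of the exponent}\label{sec:sharp}

The examples are staircase laminates, in the spirit of \cite{AFS}. For the Monge--Amp\`ere equation, the optimality of $p_*$ is due to \cite{LYYZ}. The normalization below only ensures that a spherical cap fits over $B_{10}$. The ratio $\Lambda/\lambda$ is arbitrary.

\begin{proposition}\label{prop:sharp}
Let $\sqrt{\lambda\Lambda}=1/400$ and $L=1$. For every $T\ge2$ there is a smooth convex solution of \eqref{eq:main} and \eqref{eq:hyp} with
\[
|\{x\in B_1:|\kappa|>cM\}|\ge cM^{-p_*}\qquad(1\le M\le T),
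\]
where $c$ does not depend on $T$. In particular, $\int_{B_1}|\kappa|^{p_*}\ge c\log T$.
\end{proposition}

\begin{proof}
By taking cylinders, it suffices to treat $n=2$ with $B_{1/2}$ in place of $B_1$. Let $k_0=\sqrt{\Lambda/\lambda}$, so that $p_*=(k_0+1)/(k_0-1)$. Take $1<\beta<k<k_0$ with $\beta=T^{1/J}$, and put $X_b=\diag(b,1/b)$.

Write $X_b$ as a convex combination of $\diag(b,k/b)$ and $\diag(b,1/(\beta b))$. Write the latter as a convex combination of $\diag(\beta b/k,1/(\beta b))$ and $X_{\beta b}$. Both segments have rank-one directions. They consist of positive matrices with determinant in $[1/k,k]$. The weight that reaches $X_{\beta b}$ is
\[
\varpi=\frac{k-1}{k-1/\beta}\cdot\frac{k-\beta}{\beta(k-1)}=\frac{k-\beta}{\beta k-1},\qquad\lim_{\beta\to1}\frac{\log\varpi}{\log\beta}=-\frac{k+1}{k-1}.
\]
Repeat this $J$ times, starting from $X_1=I$. Choose first $k$ close to $k_0$ and then $J$ large. For each $j\le J$, the resulting finite measure gives weight at least $\varpi^j\ge\frac12\beta^{-jp_*}$ to matrices with $X_{11}\ge\beta^j/k_0$.

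A splitting in a direction $\zeta\otimes\zeta$ is realized on an open set by adding $i^{-2}\chi(x)\pi(i\zeta\cdot x)$. Here $\chi$ is a cutoff equal to one on most of the set. The function $\pi$ is smooth and periodic, and $\pi''$ stays between the two endpoint values and takes them on almost the prescribed proportions. As $i\to\infty$, this function tends to zero in $C^1$, and its Hessian is $\chi\pi''\zeta\otimes\zeta+o(1)$. By induction, any finite sequence of splittings can be realized by a smooth compactly supported perturbation that is arbitrarily small in $C^1$. The perturbed Hessian stays arbitrarily close to the union of the segments. It is close to each final matrix on at least half the prescribed proportion of the set.

Let $u_0$ be the lower cap of the sphere of radius $20$. Then $\det D^2u_0/W^4=\sqrt{\lambda\Lambda}$ and $|Du_0|<1$ on $B_{10}$. Fill half of $B_{1/2}$ with small squares, on each of which $D^2u_0$ is close to a constant matrix $P^TP$. On each square, realize the splittings of the matrices $P^TXP$. Since $k<k_0$ and $W$ changes arbitrarily little, the new function is convex and its Gauss curvature lies in $[\lambda,\Lambda]$. Where its Hessian is close to $P^TXP$, we have $|\kappa|\ge cX_{11}$. This proves the proposition.
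\end{proof}

\end{document}
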